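# Delocalization of an Anderson insulator by a weak interaction on regular trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Hubbard model on a regular tree of any degree at least 3, in an arbitrary potential that is small compared with the square of the coupling. Above an explicit temperature and at weak coupling, its Liouvillian has purely absolutely continuous spectrum apart from the simple eigenvalue 0. The result covers random potentials that localize every one-particle state, so the interaction turns an Anderson insulator into a mixing system. We deduce eigenstate thermalization for local observables on large regular graphs. The proof uses a positive commutator on Fock space.

## 1. Introduction and main results

Whether Anderson localization survives a short-range interaction at positive particle density is a question going back to Fleishman and Anderson [FA]. Basko, Aleiner and Altshuler [BAA] and Gornyi, Mirlin and Polyakov [GMP] predicted two phases. In one, localization persists. In the other, a weak interaction makes the isolated gas relax, although all one-particle states are localized.

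Mathematical work has concentrated on the first phase. Localization is known for a fixed number of particles [AiW, CS] and, under an assumption on level statistics, for certain spin chains [Im]. For the second phase one must control an extensive interaction for infinite times. Return to equilibrium [Ro] is known for a Fermi gas whose interaction is weak and confined to a bounded region [BM], and extensive interactions have been studied on kinetic time scales [MNST]; see [JPT] for a survey. These results start from a dispersive free dynamics. We know of no published proof that a local interaction makes a completely localized gas mixing.

We prove this on regular trees. Fix $q\ge2$, and let $\mathfrak X$ be the $(q+1)$-regular tree, with root $o$ and adjacency operator $\mathsf A$. Our insulator comes from the following classical result.

**Theorem 1.1** ([KS, SW]; see also [ASW, FLSSS]). *Let $\lambda>0$ and $\xi(x)=\xi_{d(o,x)}$, where the $\xi_n$ are independent and uniform in $[-\lambda,\lambda]$. Almost surely, $-\mathsf A+\xi$ has pure point spectrum on $\ell^2(\mathfrak X)$.*

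This is one-dimensional localization, applied to the countably many half-line Jacobi matrices into which the operator decomposes (see §3.2).

Let $G$ be $\mathfrak X$ or a finite $(q+1)$-regular graph. Fix $\mu\in\mathbb R$ and put $h=-\mathsf A-\mu$. Let $a_{xs}$, for $x\in G$ and $s\in\{\uparrow,\downarrow\}$, be fermionic annihilation operators, and let $n_{xs}=a_{xs}^*a_{xs}$. For a real potential $\xi$, the Hamiltonian is
$$H=H_0+V,\qquad H_0=\sum_{x,y,s}h(x,y)a_{xs}^*a_{ys},\qquad V=U\sum_xn_{x\uparrow}n_{x\downarrow}+\sum_{x,s}\xi(x)n_{xs}.$$
On $\mathfrak X$ it generates a dynamics $\alpha_t$ of the CAR algebra. A *local observable* is a polynomial in the $a_{xs},a_{xs}^*$. On a finite graph, $\omega_G$ denotes the Gibbs state at inverse temperature $\beta$. We use two conditions.

**(TEMP)** $0\le\beta<\pi/(q-1)$.

**(WD)** $0<|U|\le U_0$ and $\sup_x|\xi(x)|\le\varepsilon_0U^2$.

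Here $U_0,\varepsilon_0>0$ are constants that depend only on $q,\beta,\mu$. No symmetry or independence is required of $\xi$.

We write $(G_n,x_n,\xi_n)\to(\mathfrak X,o,\xi)$ if the injectivity radius of the finite graph $G_n$ at $x_n$ tends to infinity and, after identifying balls, $\xi_n\to\xi$ pointwise. All potentials in such a sequence are subject to the same bound.

**Theorem 1.2.** *Assume (TEMP). There exist $U_0,\varepsilon_0>0$ such that the following holds under (WD). Along any sequence $(G_n,x_n,\xi_n)\to(\mathfrak X,o,\xi)$, the Gibbs states converge on local observables to one and the same $\alpha_t$-invariant state $\omega$. For every local $A$ there is $f_A\in L^1\cap L^\infty(\mathbb R)$ such that*
$$\omega(A^*\alpha_t(A))-|\omega(A)|^2=\int e^{itE}f_A(E)\,dE .$$
*Consequently the Liouvillian of $(\alpha_t,\omega)$ has purely absolutely continuous spectrum apart from the simple eigenvalue $0$. For all observables $A,A'$, we have $\omega(A'\alpha_t(A))\to\omega(A')\omega(A)$ as $t\to\pm\infty$.*

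**Corollary 1.3.** *Assume (TEMP), and let $\xi$ be as in Theorem 1.1, with $\lambda$ small. Almost surely:*

1. *for $U=0$, the Liouvillian has pure point spectrum;*
2. *for $(\lambda/\varepsilon_0)^{1/2}\le|U|\le U_0$, its spectrum is purely absolutely continuous apart from the simple eigenvalue $0$.*

Our second result is a quantum ergodicity theorem for many-body eigenstates. Weak eigenstate thermalization is known for translation-invariant systems and for spatially averaged observables [Mor, KuS]. Here the observable is supported near one vertex, and the system need have no spatial symmetry.

**Theorem 1.4.** *Assume (TEMP) and fix $U$. Let $G_n$ be finite $(q+1)$-regular graphs with potentials satisfying (WD), and let $x_n\in G_n$ have injectivity radius tending to infinity. Let $(\Psi_j)$ be any orthonormal eigenbasis of $H$ on $G_n$, with eigenvalues $E_j$ and Gibbs weights $\pi_j$. Let $A_n$ be observables of norm at most $1$, supported within a fixed distance of $x_n$. Then*
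$$\sum_j\pi_j\,\big|\langle\Psi_j,A_n\Psi_j\rangle-\omega_{G_n}(A_n)\big|^2\longrightarrow0 .$$

**Example.** Theorem 1.4 applies at every vertex if the girth tends to infinity. It applies at all but a vanishing fraction of the vertices of a random regular graph.

**Remark 1.5.** We do not treat $\mathbb Z^d$, where Lemma 3.2 fails, or low temperatures. The exponent in (WD) is probably not optimal.

## 2. Theorem 1.2: outline of the proof

### 2.1. A positive commutator

Let $I=G\times\{\uparrow,\downarrow\}\times\{+,-\}$ and $\mathfrak h=\ell^2(I)$. We call the last two labels the *species*. Consider the fermionic Fock space over $\mathfrak h$, with vacuum $\Omega$, annihilators $c(f)$ and $c_i=c(\delta_i)$, and number operator $N$. Let $d\Gamma$ denote second quantization and put $\mathcal D=\bigcap_k\operatorname{Dom}N^k$. We write $\langle A\rangle=\langle\psi,A\psi\rangle$ for $\psi\in\mathcal D$.

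An operator is *tame* if it equals $\sum_{k\in\mathbb Z}A_k$, where $A_k$ maps $n$ particles to $n+k$ particles with norm at most $Ce^{-c|k|}\sqrt{n(n+k)}$. A tame operator preserves $\mathcal D$, and both it and its adjoint annihilate $\Omega$. It is bounded by a multiple of $N$, as an operator and as a form, and so is its commutator with $N$. By Nelson's commutator theorem [RS, Theorem X.37], a symmetric tame operator is essentially self-adjoint on $\mathcal D$.

Sections 3–6 prove the following statement on $G=\mathfrak X$.

**Proposition 2.1.** *Under (TEMP) and (WD), the limit $\omega$ exists. There are symmetric tame operators $\mathcal L,D$ with the following properties.*

1. *The operators $B=i[\mathcal L,D]$ and $[B,D]$ are tame, and $B\ge cU^2N$ for some $c>0$.*
2. *For every local $A$ with $\omega(A)=0$ there is $\psi_A\in\mathcal D\cap\Omega^\perp$ such that $\omega(A^*\operatorname{ad}_H^kA)=\langle\psi_A,\mathcal L^k\psi_A\rangle$ for all $k\ge0$.*

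### 2.2. Absolute continuity

We use Mourre's differential inequality [Mou].

**Lemma 2.2.** *Property 1 implies that the spectral measure of $\mathcal L$ in any $f\in\mathcal D\cap\Omega^\perp$ has a bounded density.*

*Proof.* We work on $\Omega^\perp$, and constants may depend on $U$ and $f$. For $\operatorname{Im}z>0$ and $0<\eta\le1$, put $K=\mathcal L-i\eta B-z$. Then
$$-\operatorname{Im}\langle u,Ku\rangle\ge c\eta\|N^{1/2}u\|^2+\operatorname{Im}z\,\|u\|^2.$$
By Lax–Milgram, $K$ and $K^*$ are isomorphisms from $\operatorname{Dom}N^{1/2}$ onto its dual. Set $u=K^{-1}f$, $u'=(K^*)^{-1}f$ and $F(\eta)=\langle f,u\rangle$. Both $\|N^{1/2}u\|^2$ and $\|N^{1/2}u'\|^2$ are at most $C|F|/\eta$.

By tameness, $[K,\min(N,M)^{1/2}]$ is bounded from $\Omega^\perp$ to the dual of $\operatorname{Dom}N^{1/2}$, uniformly in $M$. Hence $u,u'\in\operatorname{Dom}N$. We may therefore insert $B=i[K,D]-\eta[B,D]$ into $F'=i\langle u',Bu\rangle$, which gives
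$$|F'|\le\|Df\|(\|u\|+\|u'\|)+C\eta\|N^{1/2}u\|\|N^{1/2}u'\|\le C\eta^{-1/2}(1+|F|).$$
Since $|F(1)|\le C$, Gronwall's lemma bounds $F$ uniformly in $\eta$ and $z$.

As $\eta\to0$ with $z$ fixed, $u$ stays bounded. Every weak limit equals $(\mathcal L-z)^{-1}f$, because $\mathcal D$ is a core. Thus $\langle f,(\mathcal L-z)^{-1}f\rangle$ is bounded on the upper half-plane. ∎

### 2.3. Conclusion

For local $A$ we have the standard bound $\|\operatorname{ad}_H^kA\|\le C^{k+1}k!$, uniformly in the graph. The identity $\omega([H,A])=0$ passes to the limit, so $\omega$ is invariant.

Let $\omega(A)=0$. The measure with Fourier transform $\omega(A^*\alpha_t(A))$ has moments $\omega(A^*\operatorname{ad}_H^kA)$, and by the same bound it is determined by them. By property 2, it is the spectral measure of $\mathcal L$ in $\psi_A$. Lemma 2.2 now gives the formula in Theorem 1.2. The other assertions follow from the density of local observables and the Riemann–Lebesgue lemma. ∎

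## 3. Elements of a calculus of extensive operators

### 3.1. Class of interactions

A monomial of *type* $(k,l)$ is a nonzero product $m=c_{i_1}^*\cdots c_{i_k}^*c_{j_1}\cdots c_{j_l}$. We fix one ordering for each monomial and write $|m|$ for the size of its support in $I$. An *interaction* is a formal sum $\Phi=\sum\Phi_mm$ of nonconstant monomials of even degree, with norm
$$\|\Phi\|_\kappa=\sup_i\sum_{m:\ i\in\operatorname{supp}m}e^{\kappa|m|}|\Phi_m| .$$
For observables we allow all monomials and use $|A|_\kappa=\sum_me^{\kappa|m|}|A_m|$.

An interaction is *proper* if it has no term of type $(k,0)$ or $(0,l)$. On $\mathfrak X$, it is *invariant* if it is preserved by the automorphisms of $\mathfrak X$ and by the maps $c_{x,s,\pm}\mapsto e^{\pm i\vartheta_s}c_{x,s,\pm}$.

Commutators of interactions are taken modulo constants. The commutator of two proper interactions has no constant term and is proper.

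**Lemma 3.1.** *If $\delta>0$ and $\kappa-\delta\ge1$, then*
$$\|[\Phi,\Psi]\|_{\kappa-\delta}\le\tfrac2\delta\|\Phi\|_\kappa\|\Psi\|_\kappa,\qquad |[A,\Psi]|_{\kappa-\delta}\le\tfrac2\delta|A|_\kappa\|\Psi\|_\kappa .$$

*Proof.* An even monomial commutes with any monomial of disjoint support. If the supports of $m,m'$ share $j$ indices, then $mm'$ is a signed sum of at most $2^j$ monomials supported in their union. For $\kappa'\ge1$, their total weight is at most $e^{\kappa'(|m|+|m'|)}$. Sum over a shared index and use $|m|e^{-\delta|m|}\le1/(e\delta)$. ∎

### 3.2. A time coordinate on the tree

In the rest of this section $G=\mathfrak X$. Let $\hat h$ act as $\pm h$ on the species $(s,\pm)$, and let $\mathfrak k=L^2(\mathbb R_\tau;\ell^2)$.

Translation representations are a standard tool for thermal Liouvillians [JP]. On the tree, such a representation localizes all vertices near time zero simultaneously.

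**Lemma 3.2.** *There is an isometry $\iota:\mathfrak h\to\mathfrak k$, a direct sum over the species, such that*
$$(\iota e^{-it\hat h}f)(\tau)=(\iota f)(\tau-t),\qquad \sup_{i\in I}\big\||\tau|^{2/3}\iota\delta_i\big\|<\infty .$$

*Proof.* We use the usual decomposition into chains $(e_r)_{r\ge0}$, as in [AF]. One chain consists of the normalized indicators of the spheres around $o$.

The other chains are indexed by a vertex $y$ and an element $\zeta$ of an orthonormal basis of the zero-sum functions on its children. The vector $e_r$ equals $q^{-r/2}\zeta(y')$ on the descendants at distance $r$ of each child $y'$, and vanishes elsewhere.

These vectors form an orthonormal basis, and $\mathsf A$ acts on each chain as a Jacobi matrix. A given $\delta_x$ meets at most one vector of each chain. Its components with index $r$ have total squared norm at most $q^{-r}$.

In the spectral representation of a chain in $L^2(d\lambda)$, the vector $e_r$ becomes $P_r\sqrt\varrho$. Here $\varrho$ is the Kesten–McKay or the semicircle density on $[-2\sqrt q,2\sqrt q]$. The polynomial $P_r$ is a bounded combination of at most two Chebyshev polynomials, so its $C^1$ norm on this interval is $O((1+r)^3)$.

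The function $\sqrt\varrho$ is a smooth multiple of $(4q-\lambda^2)_+^{1/4}$, which belongs to $H^{\sigma}(\mathbb R)$ for $\sigma<3/4$. Hence $\|P_r\sqrt\varrho\|_{H^{2/3}}\le C(1+r)^3$. Define $\iota$ by Fourier transformation in the energy variable of $\hat h$. The bound follows from $\sum_rq^{-r}(1+r)^6<\infty$. ∎

Fix a smooth odd function $\varphi$ with
$$|\varphi|\le1,\qquad\varphi(x)=\tfrac34x\ \text{ on }[-1,1],\qquad\varphi'(x)\asymp(1+|x|)^{-5/4}.$$
For $T\ge1$ put $b(\tau)=T^{-1}\varphi'(\tau/T)$ and
$$g=\iota^*\varphi(\tau/T)\iota,\qquad D_0=d\Gamma(g),\qquad B_0=i[d\Gamma(\hat h),D_0]=d\Gamma(\iota^*b\iota)\ge0 .$$
Constants in the rest of this section may depend on $T$ and on the interactions involved.

**Lemma 3.3.** *Let $\Phi,\Psi$ be proper self-adjoint interactions with finite norm $\|\cdot\|_3$. Then $\Phi$, $[\Phi,D_0]$, $[[\Phi,D_0],D_0]$ and $[[\Phi,D_0],\Psi]$ are tame. The first two are bounded as forms by $C\|\Phi\|_3N$, with $C$ absolute.*

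*Proof.* In a matrix element of a proper monomial, keep the leftmost creator and the rightmost annihilator, and bound the other factors by $1$. Cauchy–Schwarz and $\sum_i\|c_i\psi\|^2=\langle N\rangle$ give the form bound. Its constant decays exponentially in the degree, which gives tameness.

A commutator with $D_0$ replaces one vector $\delta_i$ by $g\delta_i$, in each factor in turn. Since $\sum_i\|c(g^k\delta_i)\psi\|^2\le\langle N\rangle$, the same argument handles the next two operators.

By the Leibniz rule, the last operator is a sum of four terms $\pm\sum_{i,j}g_{ij}E_i^*E_j'$. Each family $E,E'$ is one of $c_j$, $[\Phi,c_j]$, $[\Psi,c_j]$, $[[\Phi,c_j],\Psi]$. Introduce auxiliary modes $d_j$. By Lemma 3.1, $\sum_jd_j^*E_j$ is a proper interaction with finite norm $\|\cdot\|_1$. Cauchy–Schwarz gives $\sum_j\|E_j\psi\|^2\le C\langle N\rangle$, again with exponential decay in the degree. We conclude using $\|g\|\le1$. ∎

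### 3.3. Pairs of excitations

The operator $B_0$ does not dominate $N$, because it is small on excitations with large $|\tau|$. It does control pairs of excitations.

**Lemma 3.4.** *Let each of the families $(f_i)$, $(f'_i)$ be $(\delta_i)$ or $(g\delta_i)$. If $w_{ij}\ge0$ has bounded row and column sums, then*
$$\sum_{i,j}w_{ij}\|c(f_i)c(f_j')\psi\|^2\le C\langle B_0\rangle .$$

*Proof.* Write $f_i=\iota^*M\iota\delta_i$, where $M$ is a function of $\tau$ bounded by $1$. Let $1_k$ be the indicator of $2^k\le1+|\tau|<2^{k+1}$, and put $f_i^k=\iota^*1_kM\iota\delta_i$. Lemma 3.2 gives $\|f_i^k\|\le C2^{-2k/3}$. Moreover,
$$\sum_i\|c(f_i^k)\psi\|^2\le\langle d\Gamma(\iota^*1_k\iota)\rangle\le C2^{5k/4}\langle B_0\rangle .$$

Decompose $f'_j$ in the same way. In each product of two pieces, anticommute the piece with the larger dyadic index to the left and use $\|c(f)\|=\|f\|$. By Minkowski's inequality, the square root of the required sum is at most
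$$C\sum_{k\le l}2^{5k/8-2l/3}\langle B_0\rangle^{1/2}.$$
This converges because $5/8<2/3$. ∎

**Corollary 3.5.** *Let $\Phi$ be proper with $\|\Phi\|_1<\infty$, and let $\Phi'$ be $\Phi$ or $[\Phi,D_0]$.*

1. *If all terms of $\Phi$ have degree at least $4$, then $|\langle\Phi'\rangle|\le C\langle B_0\rangle^{1/2}\langle N\rangle^{1/2}$.*
2. *If $\Phi$ has type $(2,2)$, then $|\langle\Phi'\rangle|\le C\langle B_0\rangle$.*
3. *If $\Phi$ is invariant of type $(1,1)$, then $|\langle[\Phi,D_0]\rangle|\le C\langle B_0\rangle$.*

*Proof.* For the first two assertions, argue as in Lemma 3.3, keeping two factors at one end or at both ends, and apply Lemma 3.4.

For the third, write $\Phi=d\Gamma(k)$. By invariance, $k$ is diagonal in the species, with a summable radial kernel on each. The operator summing over the sphere of radius $r$ is a polynomial in $\mathsf A$ whose $j$-th derivative on the spectrum is $O((1+r)^{2j+1}q^{r/2})$. Hence, on each species, $k$ is a $C_c^\infty$ function of $\hat h$.

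Thus $\iota$ intertwines $k$ with convolution by a Schwartz function $\check k$, and likewise for the adjoints. So $[k,g]$ is the compression of the kernel
$$\check k(\tau-\tau')\big(\varphi(\tau'/T)-\varphi(\tau/T)\big).$$
This is bounded by $C\sqrt{b(\tau)b(\tau')}\,(1+|\tau-\tau'|)^{-2}$, and Schur's test applies. ∎

### 3.4. Terms of type (3,1)

For these terms we need an explicit constant. Given $u:\mathfrak h\to\mathfrak h^{\otimes3}$, set
$$X(u)=6^{-1/2}\sum u(i,j,k;l)\,c_i^*c_j^*c_k^*c_l .$$
If $u$ takes antisymmetric values, it is the restriction of $X(u)$ to one particle. We call $u$ a *vertex* if in addition $\|X(u)\|_1<\infty$. A subscript $1$ on an operator means that it acts on the first tensor factor.

Lemma 3.2 and Schur's test give, for every vertex $u$,
$$\big\||\tau|^{2/3}\iota_1u\big\|<\infty.\tag{3.1}$$

**Lemma 3.6.** *Let $z:\mathfrak h\to\mathfrak k\otimes\mathfrak h^{\otimes2}$ be a finite sum of terms $M(\tau)\iota_1uk$, where $u$ is a vertex, $k\in\{1,g\}$ and $|M(\tau)|\le C(1+|\tau|)^{2/3}$. Then*
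$$|\langle X(\iota_1^*b^{1/2}z)\rangle|^2\le\langle B_0\rangle\Big(\tfrac13\langle d\Gamma(z^*z)\rangle+C\langle B_0\rangle\Big).$$

*Proof.* Take an orthonormal basis $(e_\alpha)$ of $\mathfrak k$, and put $F_\alpha=\sum z(\alpha,j,k;l)c_j^*c_k^*c_l$. Since $\sum_\alpha\|c(\iota^*b^{1/2}e_\alpha)\psi\|^2=\langle B_0\rangle$, Cauchy–Schwarz bounds the left side by
$$\tfrac16\langle B_0\rangle\sum_\alpha\langle F_\alpha^*F_\alpha\rangle\le\tfrac16\langle B_0\rangle\sum_\alpha\langle\{F_\alpha^*,F_\alpha\}\rangle .$$

Expanding the vertices in their entries, write $F_\alpha=\sum_mu_m\langle e_\alpha,\zeta_m\rangle P_m^*c(f_m)$. Here $P_m$ is a product of two $c_i$, the vector $f_m$ is $\delta_{l_m}$ or $g\delta_{l_m}$, and $\sup_m\|\zeta_m\|<\infty$. The anticommutation relations give
$$\{c(f_m)^*P_m,\ P_{m'}^*c(f_{m'})\}=c(f_m)^*[P_m,P_{m'}^*]c(f_{m'})+\langle f_{m'},f_m\rangle P_{m'}^*P_m .$$
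After normal ordering $[P_m,P_{m'}^*]$, there are three contributions.

- Its scalar part contributes $2\,d\Gamma(z^*z)$, because $z$ is antisymmetric in its last two factors.
- Its quadratic part vanishes unless $P_m$ and $P_{m'}$ share an index. The resulting terms have two creators and two annihilators, with weights $O(|u_m||u_{m'}|)$. Their sum is $O(\langle B_0\rangle)$ by Lemma 3.4.
- The last term contributes $\|\sum_m\bar u_m\bar\zeta_m\otimes f_m\otimes P_m\psi\|^2$. Treat the summands of $z$ separately, use $\|g\|\le1$, and group by $l_m$. This gives the bound $C\sum_m|u_m|\|P_m\psi\|^2$, which is $O(\langle B_0\rangle)$ by Lemma 3.4. ∎

## 4. The thermal state as a Fock vacuum

### 4.1. The free gas

Put $p_\pm=(1+e^{\mp\beta h})^{-1/2}$. On the tree, the resolvent of $\mathsf A$ at $q\zeta+\zeta^{-1}$ has a kernel proportional to $\zeta^{d(x,y)}$, which is summable for $|\zeta|<1/q$. So the spectrum of $\mathsf A$ on $\ell^1(\mathfrak X)$ lies in the filled ellipse with semi-axes $q+1$ and $q-1$.

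By (TEMP), the functions defining $p_\pm$ are holomorphic near this ellipse. By Runge's theorem, $p_\pm$ are limits of polynomials in $\mathsf A$ in the $\ell^1$ operator norm. The convergence is uniform in $G$, since passing to a quotient of the tree does not increase this norm of a polynomial. This is our only use of (TEMP).

The Araki–Wyss representation [AW] is
$$a_{xs}=c_{s+}(p_+\delta_x)+c_{s-}(p_-\delta_x)^*,\qquad \tilde a_{xs}=c_{s-}(p_+\delta_x)-c_{s+}(p_-\delta_x)^*.$$
These are two mutually anticommuting copies of the CAR algebra. A tilde on an operator will mean that $a$ is replaced by $\tilde a$. One checks that $H_0-\tilde H_0=d\Gamma(\hat h)$.

Expand $\sum_x(n_{x\uparrow}n_{x\downarrow}-\tilde n_{x\uparrow}\tilde n_{x\downarrow})$ in normal order. Its part of type $(3,1)$ is $X(v)$ for a vertex $v$.

This vertex sends the species $(s,\sigma)$ to the three distinct species $(s,\sigma),(\bar s,\sigma),(\bar s,-\sigma)$, where $\bar s$ is the opposite spin. The four target spaces are orthogonal. Identifying each with $\ell^2(\mathfrak X)^{\otimes3}$, we have, up to an overall sign on each species,
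$$v=(p_+\otimes p_+\otimes p_-)Jp_++(p_-\otimes p_-\otimes p_+)Jp_-,\qquad J\delta_x=\delta_x\otimes\delta_x\otimes\delta_x.\tag{4.1}$$

### 4.2. The interacting gas

**Proposition 4.1.** *Assume (TEMP), and let $\eta=|U|+\|\xi\|_\infty$ be small. Then the limit state $\omega$ exists. On $\mathfrak X$ there are a proper self-adjoint interaction $L$ and, for each local $A$, a series $\Theta A$ with $|\Theta A|_9<\infty$, such that*
$$\omega(A)=\langle\Omega,(\Theta A)\Omega\rangle,\qquad\omega(A^*\operatorname{ad}_H^kA)=\langle(\Theta A)\Omega,(\operatorname{ad}_L^k\Theta A)\Omega\rangle.\tag{4.2}$$
*Moreover,*
$$L=d\Gamma(\hat h)+UL_1+U^2L_2+R,\qquad\|R\|_9\le C(|U|^3+\|\xi\|_\infty).$$
*The interactions $L_1,L_2$ are proper, self-adjoint, invariant, independent of $(U,\xi)$, and have finite norm $\|\cdot\|_9$. The degree of $L_1$ is at most $4$, and its part of type $(3,1)$ is $X(v)$.*

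*Proof. Purification.* First let $G$ be finite. The vector $\Omega_\infty=e^{\beta H_0/2}\Omega$ is annihilated by all $a_{xs}-\tilde a_{xs}^*$ and $\tilde a_{xs}+a_{xs}^*$. It therefore induces a multiple of the trace on the algebra of the $a$'s, and $H\Omega_\infty=\tilde H\Omega_\infty$.

Put $H_u=H_0+uV$ and $\Omega_u=e^{-\beta H_u/2}\Omega_\infty$. After normalization, $\Omega_1$ induces $\omega_G$. It is annihilated by $H-\tilde H$. Also
$$\partial_u\Omega_u=Z(u)\Omega_u,\qquad Z(u)=-\int_0^{\beta/2}e^{-sH_u}Ve^{sH_u}\,ds=\sum_{m\ge0}u^mZ_m .$$
By the Dyson expansion, $Z_m$ is an integral over a simplex of $m$-fold commutators of the operators $e^{-sH_0}Ve^{sH_0}$. Modulo constants, these operators have norm $\|\cdot\|_{11}=O(\eta)$. Lemma 3.1 with $\delta=1/m$ gives $\|Z_m\|_{10}\le(C\eta)^{m+1}$.

*A unitary flow.* Let $\mathcal K\Phi$ be the pure creation part of $\Phi$ minus its adjoint, so that $\|\mathcal K\Phi\|_\kappa\le2\|\Phi\|_\kappa$. Define maps $\Theta_n$ by $\Theta_0=\mathrm{id}$ and
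$$n\,\Theta_n\Phi=\sum_{j+l+m=n-1}[\Theta_j\Phi,\mathcal K\Theta_lZ_m].$$
We estimate them by Cauchy–Kovalevskaya majorants. We claim that
$$\|\Theta_n\Phi\|_{10-\delta}\le k_n(C\eta/\delta)^n\|\Phi\|_{10}\qquad(0<\delta\le1),$$
where $k_0=1$ and $k_n=4e\sum_{j+l\le n-1}k_jk_l$.

To see this, apply the induction hypothesis with $\delta(1-1/n)$ and Lemma 3.1 with $\delta/n$. The loss $n$ cancels the factor on the left, and $(1-1/n)^{1-n}\le e$. The generating function of the $k_n$ solves $k=1+4exk^2/(1-x)$, so they grow at most exponentially. The same bounds hold for observables.

Thus $\Theta(u)=\sum u^n\Theta_n$ converges for $|u|\le1$ and small $\eta$, uniformly in $G$. Put $K(u)=\mathcal K\Theta(u)Z(u)$, and let the unitary $W_u$ solve $W_u'=W_uK(u)$ with $W_0=1$.

The recursion says that $\Theta(u)\Phi=W_u^*\Phi W_u$. By the definition of $\mathcal K$, the derivative of $W_u\Omega$ is $Z(u)W_u\Omega$ plus a scalar multiple of $W_u\Omega$. Hence $W_u\Omega$ is proportional to $\Omega_u$.

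Set $\Theta=\Theta(1)$ and $L=\Theta(H-\tilde H)$. Then $L\Omega=0$, so the self-adjoint operator $L$ is proper. Formula (4.2) holds for $\omega_G$.

*Passage to the tree.* The same series define $\Theta$ and $L$ on $\mathfrak X$. Truncate them, and replace $p_\pm$ and $e^{sh}$ by polynomial approximations. This changes any coefficient of $L$, or either right side of (4.2), by an arbitrarily small amount, uniformly in $G$. The truncated quantities depend continuously on the data in a fixed ball.

All these quantities therefore converge when $(G_n,x_n,\xi_n)\to(\mathfrak X,o,\xi)$. Such sequences exist, since there are regular graphs of arbitrarily large girth. This proves that $\omega$ exists, that (4.2) holds, and that $L$ is proper on the tree.

*Expansion.* Each $\Theta_n$ is a real homogeneous polynomial of degree $n$ in $(U,\xi)$, and our bounds apply to its multilinear form. This gives the estimate on $R$. For $\xi=0$, the construction preserves invariance. Finally, the first-order correction $[d\Gamma(\hat h),\mathcal KZ_0]$ has only pure creation and pure annihilation terms. Hence $L_1$ is the proper part of $\sum_x(n_{x\uparrow}n_{x\downarrow}-\tilde n_{x\uparrow}\tilde n_{x\downarrow})$. ∎

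## 5. Fermi's golden rule on the tree

Let $h^{(3)}$ be the sum of $\hat h$ over three tensor factors, and put $v_t=e^{-ith^{(3)}}ve^{it\hat h}$. These are vertices, with norms locally bounded in $t$.

**Lemma 5.1.** *On each species, $v_s^*v_t=\gamma_{t-s}(\mathsf A)$, where $\|\gamma_t\|_\infty\le C(1+|t|)^{-3}$. The operator $\gamma=\int\gamma_t(\mathsf A)\,dt$ is a continuous function of $\mathsf A$ and satisfies $\gamma\ge\gamma_*>0$.*

*Proof.* Let $\varrho$ be the Kesten–McKay density, and let $S_\lambda(r)$ be the spherical function normalized by $S_\lambda(0)=1$. The kernel of $F(\mathsf A)$ is $\int F(\lambda)S_\lambda(d(x,y))\varrho(\lambda)\,d\lambda$. A summable radial kernel $k$ has spectral multiplier $\sum_y(kS_\lambda)(d(o,y))$.

For $\lambda_1,\lambda_2,\lambda_3,\lambda\in[-2\sqrt q,2\sqrt q]$, define
$$Q(\lambda_1,\lambda_2,\lambda_3,\lambda)=\sum_y(S_{\lambda_1}S_{\lambda_2}S_{\lambda_3}S_\lambda)(d(o,y)).$$
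Each derivative of $S_\lambda(r)$ in $\lambda$ is bounded by $q^{-r/2}$ times a polynomial in $r$. So $Q$ is smooth on the closed cube. It is nonnegative, because it is the multiplier of a product of three positive definite kernels. Also $Q(\lambda,0,0,\lambda)\ge1$, since every summand is then a square.

Regard $p_\pm$ as functions of $\lambda$, and set
$$M=\sum_\pm p_\pm(\lambda_1)p_\pm(\lambda_2)p_\mp(\lambda_3)p_\pm(\lambda)>0 .$$
The kernel of $J^*(F_1(\mathsf A)\otimes F_2(\mathsf A)\otimes F_3(\mathsf A))J$ is the pointwise product of the three kernels. By (4.1), on the species $(s,\sigma)$,
$$\gamma_t(\lambda)=\int e^{i\sigma t(\lambda_1+\lambda_2-\lambda_3-\lambda)}M^2Q\prod_{j=1}^3\varrho(\lambda_j)\,d\lambda_j .$$
The density $\varrho$ is absolutely continuous and vanishes at both edges. One integration by parts in each variable gives the decay.

By Fourier inversion,
$$\gamma(\lambda)=2\pi\iint\Big(M^2Q\prod_j\varrho(\lambda_j)\Big)\Big|_{\lambda_3=\lambda_1+\lambda_2-\lambda}\,d\lambda_1\,d\lambda_2 .$$
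The integrand is nonnegative. It is positive when $\lambda_1$ is an interior point close to $\lambda$ and $\lambda_2$ is close to $0$. Thus $\gamma$ is continuous and positive on the whole closed band. ∎

For continuous real functions $\chi_1,\chi_2$ on $[-1,1]$, dominated convergence now gives, in norm as $T\to\infty$,
$$\frac1T\Big(\int_{-T}^T\chi_1(s/T)v_s\,ds\Big)^*\int_{-T}^T\chi_2(t/T)v_t\,dt\longrightarrow\gamma\int_{-1}^1\chi_1\chi_2 .\tag{5.1}$$

## 6. Proof of Proposition 2.1

We add to $D_0$ a correction that extracts the golden rule. This device is due to Bach, Fröhlich, Sigal and Soffer [BFSS], and was used for Liouvillians by Merkli [Me]. Section 3 allows us to apply it with errors proportional to the number of excitations.

### 6.1. Averaging the vertex

Put $\chi(x)=\frac9{16}(1-x^2)$, and define three vertices:
$$\bar v=\frac1{2T}\int_{-T}^Tv_t\,dt,\qquad y=\frac1{2T}\int_{-T}^T\int_0^tv_s\,ds\,dt,\qquad w=-i\int_{-T}^T\chi(t/T)v_t\,dt .$$
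Let $Y=X(y)+X(y)^*$ and $D_1=X(w)+X(w)^*$. We take
$$\mathcal L=e^{iU\operatorname{ad}Y}L,\qquad\psi_A=(e^{iU\operatorname{ad}Y}\Theta A)\Omega,\qquad D=D_0+UD_1 .$$

By Lemma 3.1, the exponentials converge in the norms of index $8$ if $|U|$ is small in terms of $T$. They preserve commutators and products of observables. They also preserve vacuum expectations, because $Y$ is proper. So (4.2) gives property 2. The tameness assertions follow from Lemmas 3.1 and 3.3.

We have
$$\mathcal L=d\Gamma(\hat h)+U\mathcal L_1+U^2\mathcal L_2+\mathcal R,\qquad\|\mathcal R\|_8\le C_T(|U|^3+\|\xi\|_\infty),$$
with $\mathcal L_1,\mathcal L_2$ invariant and $\mathcal L_1=L_1+i[Y,d\Gamma(\hat h)]$. Since $\dot v_t=-i(h^{(3)}v_t-v_t\hat h)$, the part of type $(3,1)$ of $\mathcal L_1$ is $X(\bar v)$.

Thus $B=B_0+UB_1+U^2B_2+B_3$, where
$$B_1=i[\mathcal L_1,D_0]+i[d\Gamma(\hat h),D_1],\qquad B_2=i[\mathcal L_2,D_0]+i[\mathcal L_1,D_1],$$
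and
$$|\langle B_3\rangle|\le C_T(|U|^3+\|\xi\|_\infty)\langle N\rangle.\tag{6.1}$$

### 6.2. The first-order term

By Corollary 3.5, the parts of $B_1$ of types $(1,1)$ and $(2,2)$ are bounded by $C_TB_0$. What remains is $X(u)+X(u)^*$, with
$$u=i(\bar vg-3g_1\bar v)+i(h^{(3)}w-w\hat h).$$
Integrate by parts in the last term, using $\chi(\pm1)=0$ and $\chi'=-\frac32\varphi$ on $[-1,1]$. This gives $u=\iota_1^*b^{1/2}z$, where
$$z=\frac i{2T}\,b^{-1/2}\int_{-T}^T\Big(\iota_1v_tg-3\big(\varphi(\tau/T)-\varphi(t/T)\big)\iota_1v_t\Big)dt .$$

Since $b^{-1/2}$ grows like $|\tau|^{5/8}$, Lemma 3.6 applies. The inequality $2xy\le\frac12x^2+2y^2$ then gives, for $|U|\le1$,
$$|U\langle B_1\rangle|\le\big(\tfrac12+C_T|U|\big)\langle B_0\rangle+\tfrac23U^2\langle d\Gamma(z^*z)\rangle.\tag{6.2}$$

We now evaluate $z^*z$ for large $T$. Put $m=(\varphi')^{-1/2}$. Uniformly for $|x|\le1$ and $x'\in\mathbb R$,
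$$|m(x')-m(x)|+m(x')|\varphi(x')-\varphi(x)|\le C|x'-x|^{2/3}.$$
By Lemma 3.2 and (3.1), $\||\tau-t|^{2/3}\iota_1v_t\|$ is finite and independent of $t$. Taking $x=t/T$ and $x'=\tau/T$, we obtain
$$z=i(4T/3)^{1/2}\iota_1\bar vg+O(T^{-1/6}).$$

By (5.1), $T\bar v^*\bar v\to\gamma/2$. Also $\|[\hat h,g]\|=O(1/T)$, so polynomial approximation gives $\|[\gamma^{1/2},g]\|\to0$. Since $\|g\|\le1$, we conclude that
$$z^*z=\tfrac23\,g\gamma g+o(1)\le\tfrac23\gamma+o(1)\qquad(T\to\infty).\tag{6.3}$$

### 6.3. The second-order term

The part of type $(1,1)$ of $i[\mathcal L_1,D_1]$ is the second quantization of $i(\bar v^*w-w^*\bar v)$. By (5.1),
$$i(\bar v^*w-w^*\bar v)\longrightarrow\gamma\int_{-1}^1\chi=\tfrac34\gamma.\tag{6.4}$$
By Corollary 3.5, all other terms of $\langle B_2\rangle$ are bounded by
$$C_T\big(\langle B_0\rangle+\langle B_0\rangle^{1/2}\langle N\rangle^{1/2}\big).$$

### 6.4. Conclusion

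The gain in (6.4) exceeds the loss in (6.2)–(6.3), since $\frac34-\frac49=\frac{11}{36}>\frac14$. Fix $T$ so large that
$$i(\bar v^*w-w^*\bar v)-\tfrac23z^*z\ge\tfrac14\gamma_* .$$
We have $U^2\langle B_0\rangle^{1/2}\langle N\rangle^{1/2}\le|U|\langle B_0\rangle+|U|^3\langle N\rangle$. Combining (6.1), (6.2) and §6.3 therefore yields
$$B\ge\big(\tfrac12-C_T|U|\big)B_0+\big(\tfrac14\gamma_*U^2-C_T|U|^3-C_T\|\xi\|_\infty\big)N .$$
For small $U_0$ and $\varepsilon_0$, condition (WD) gives $B\ge\frac18\gamma_*U^2N$. This proves Proposition 2.1, and hence Theorem 1.2. ∎

## 7. Proofs of Corollary 1.3 and Theorem 1.4

*Proof of Corollary 1.3.* The second assertion is Theorem 1.2, which applies to every realization of $\xi$.

For $U=0$, Theorem 1.1 gives an eigenbasis $(f_k)$ of $h+\xi$. Monomials in the $a_s(f_k)$ and their adjoints are eigenoperators of $\alpha_t$, and they span a dense subspace of the CAR algebra. Applied to the GNS vector, they give a total set of eigenvectors of the Liouvillian. ∎

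*Proof of Theorem 1.4.* We use the spectral form of Shnirelman's time-averaging argument [Sh]. As in the one-particle theorem of Anantharaman and Le Masson [ALM], it reduces the variance on a finite graph to a question on the covering tree.

It suffices to show that every subsequence has a further subsequence along which the variance tends to zero. By compactness, we may assume that $(G_n,x_n,\xi_n)\to(\mathfrak X,o,\xi)$ and that $A_n$ converges to a local observable $A$. Put $A_n'=A_n-\omega_{G_n}(A_n)$ and
$$\nu_n=\sum_{j,k}\pi_j\,|\langle\Psi_k,A_n'\Psi_j\rangle|^2\,\delta_{E_k-E_j}.$$
The variance is at most $\nu_n(\{0\})$.

The $l$-th moment of $\nu_n$ is $\omega_{G_n}(A_n'^*\operatorname{ad}_H^lA_n')$. It converges to the $l$-th moment of the measure $f_A(E)\,dE$ of Theorem 1.2. That measure is determined by its moments, so $\nu_n$ converges to it weakly. It has no atom at $0$, and therefore $\nu_n(\{0\})\to0$. ∎
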